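# Sharp Lifshitz tail and Poisson statistics for the two-dimensional Anderson Hamiltonian with white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact upper tail of the renormalized self-intersection local time of planar Brownian motion and of the Brownian bridge. It follows that the exponential moment is infinite at the Bass–Chen critical value. For $-\frac12\Delta-\xi$ with planar white noise $\xi$, we deduce that the density of states is analytic and find its exact Lifshitz tail. We then prove that the lowest eigenvalues in a large square have Poisson statistics, with uniformly distributed localization centres and a deterministic eigenfunction profile.

## 1. Introduction

### 1.1 Setting

We write $\|\cdot\|$ for the $L^2$ norm or the operator norm. The pairing $\langle f,g\rangle=\int fg$ is bilinear, and $f_z=f(\cdot-z)$. Put
$$p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t},\qquad c_\varepsilon=\tfrac1{2\pi}\log(1/\varepsilon).$$
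Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ on $\mathbb R^2$, and set
$$\tau=\tfrac12\|Q\|^2\approx5.850,\qquad\theta=\frac\tau{2\pi}\approx0.931,\qquad q=\frac Q{\|Q\|},\qquad V=\tfrac12Q^2=\tau q^2 .$$

Let $X$ be a planar Brownian motion (case $b=0$) or a Brownian bridge from $0$ to $0$ (case $b=1$) on $[0,t]$. Its renormalized self-intersection local time is
$$\beta_t=\lim_{\varepsilon\to0}\beta_t^\varepsilon,\qquad\beta_t^\varepsilon=\iint_{0<r<s<t}p_\varepsilon(X_s-X_r)\,dr\,ds-tc_\varepsilon .$$
We write $\beta=\beta_1$. It differs from the usual centred version by a constant. Brownian scaling gives, jointly in $\varepsilon$,
$$\beta_t^\varepsilon\overset d=t\beta_1^{\varepsilon/t}+\frac{t\log t}{2\pi}.\tag{1}$$

For a square $\Lambda$, let $H_{\Lambda,\varepsilon}=-\frac12\Delta-\xi_\varepsilon+c_\varepsilon$ with Dirichlet conditions, where $\xi_\varepsilon=p_{\varepsilon/2}*\xi$. We use two known facts.

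**(H1)** As $\varepsilon\to0$, $H_{\Lambda,\varepsilon}$ converges in probability, in the norm resolvent sense, to an operator $H_\Lambda$ with compact resolvent, and its eigenvalues converge. Operators on separated squares are independent [La, CZ, MZ].

**(H2)** There is $t_0>0$ such that, for $t<t_0$ and $X$ a bridge, $\mathbb Ee^{\beta_t}<\infty$ and
$$\mathbb E\operatorname{Tr}e^{-tH_\Lambda}=\frac1{2\pi t}\int_\Lambda\mathbb E\big[e^{\beta_t};\,x+X\subset\Lambda\big]\,dx .$$
See [Ma, GP], and [DG] for the version with a confining potential.

Let $N_\Lambda(\lambda)$ count the eigenvalues of $H_\Lambda$ strictly below $\lambda$, and let $\Lambda_L=(0,L)^2$. The integrated density of states is $N(\lambda)=\lim_{L\to\infty}L^{-2}\mathbb EN_{\Lambda_L}(\lambda)$.

### 1.2 Previous results

To my knowledge, the best rigorous results give only the leading order.

* Le Gall [LG] showed that $\mathbb Ee^{t\beta}$ has a critical parameter. Bass and Chen [BC] proved $\log\mathbb P(\beta>x)\sim-\tau x$. This identifies the critical parameter as $\tau$ but does not decide the case $t=\tau$.
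* Matsuda [Ma] extended this to bridges and proved $\log N(-E)\sim-\tau E$; see also [MZ]. Finer asymptotics were predicted through non-rigorous instanton calculations by Cardy [Ca] and Brézin and Parisi [BP].
* Chouk and van Zuijlen [CZ] proved that the $n$-th eigenvalue of $H_{\Lambda_L}$ is asymptotic to $-(2/\tau)\log L$. Hsu and Labbé [HsL] obtained the leading order for all $d\le3$.

For $d=1$, McKean [Mc] and Dumaz and Labbé [DL] proved Gumbel and Poisson limits and identified the eigenfunction profile. Hsu and Labbé [HsL] conjectured that this picture persists for $d=2,3$.

### 1.3 New results

**Theorem 1.** Let $b\in\{0,1\}$, and let $A_b\in(0,\infty)$ be the constant in (4). Then
$$\mathbb P(\beta>x)\sim A_b\,(2\tau x)^{b+\frac12-\theta}e^{-\tau x}\qquad(x\to\infty).$$
Consequently $\mathbb Ee^{\tau\beta}=\infty$, and $(\tau-t)^{b+\frac32-\theta}\,\mathbb Ee^{t\beta}$ has a finite positive limit as $t\uparrow\tau$.

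**Theorem 2.** The function $N$ is real analytic. Its derivative $\rho$ increases strictly from $0$ to $1/2\pi$. With $C_*=2^{3/2-\theta}\tau^{1/2}A_1/2\pi$, as $E\to\infty$,
$$N(-E)\sim C_*E^{\frac32-\theta}e^{-\tau E},\qquad\rho(-E)\sim\tau N(-E).$$

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H_{\Lambda_L}$, with real orthonormal eigenfunctions $\phi_n$. Define
$$a_L=\frac1\tau\Big(2\log L+\big(\tfrac32-\theta\big)\log\frac{2\log L}\tau+\log C_*\Big),\qquad q_{E,z}(x)=\sqrt{2E}\;q\big(\sqrt{2E}(x-z)\big).$$
Let $z_n\in\overline{\Lambda_L}$ be a measurably chosen minimizer of $\min_\pm\|\phi_n\pm q_{a_L,z}\|$.

**Theorem 3.** As $L\to\infty$, the points $\big(\tau(\lambda_n+a_L),\,z_n/L\big)_{n\ge1}$ converge in law to a Poisson process on $[-\infty,\infty)\times[0,1]^2$ with intensity $e^x\,dx\,dz$. In particular,
$$\mathbb P\big(\tau(\lambda_1+a_L)>x\big)\to\exp(-e^x).$$
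For each $n$, $\min_\pm\|\phi_n\pm q_{a_L,z_n}\|\to0$ in probability.

This proves the conjectured picture for $d=2$ for the eigenvalues, the centres, and the eigenfunction profile in $L^2$. We do not treat $d=3$ or the local profile of the noise.

### 1.4 Method

Djellouli and Gaudreau Lamarre [DG] obtain optimal small-time estimates for the trace as follows. They write its moments in terms of bridge intersection local times, extract the time dependence by scaling, and integrate over the base point before estimating. We work at the opposite end, where the expected trace blows up, and use a similar trace formula (H2) and scaling (1). There a base-point integral accounts for the translations of the instanton in [Ca, BP].

The general strategy is Laplace's method with degenerate maxima, as in [Bo]. The renormalization is manageable because a polynomially small cutoff is accurate outside a negligible event. At that cutoff the noise is still a small form perturbation, so ordinary perturbation theory applies.

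## 2. Preliminaries

### 2.1 The ground state

We use the following classical facts [W, Kw, Li].

**(Q1)** $Q$ and its derivatives are $O(e^{-|x|})$. The inequality $\|u\|_4^4\le\tau^{-1}\|u\|^2\|\nabla u\|^2$ holds, with equality at $q$. Also $\|\nabla q\|=1$, $\|V\|^2=\tau$ and $\langle V,q^2\rangle=1$.

**(Q2)** If real $u_n$ satisfy $\|u_n\|=1$, $\|\nabla u_n\|\to1$ and $\|u_n\|_4^4\to1/\tau$, then $u_n\to q$ in $H^1$, up to signs and translations.

**(Q3)** The operator $L_+=-\Delta+1-3Q^2$ is nonnegative on $Q^\perp$, and its kernel is spanned by $\partial_1Q,\partial_2Q$.

Testing (Q1) on a Gaussian gives $\theta\le1$. No other numerical information about $\theta$ is needed.

**Lemma 4.** For each $\delta>0$ there is $c>0$ with the following property. If $g,u$ are real, $\|g\|^2\le\tau+c$, $\|u\|=1$ and $\langle g,u^2\rangle-\frac12\|\nabla u\|^2\ge\frac12-c$, then $\|g-V_z\|+\|u\pm q_z\|\le\delta$ for some $z$ and some sign.

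*Proof.* By Cauchy–Schwarz and (Q1),
$$\langle g,u^2\rangle-\tfrac12\|\nabla u\|^2\le\frac{\|g\|^2}{2\tau}-\frac12\Big(\|\nabla u\|-\frac{\|g\|}{\sqrt\tau}\Big)^2 .$$
Along any sequence with $c\to0$, we therefore have $\|g\|^2\to\tau$, $\|\nabla u\|\to1$ and $\langle g,u^2\rangle\to1$. Hence $\|u\|_4^4\to1/\tau$ and $\|g-\tau u^2\|\to0$. Apply (Q2). ∎

The operator $h=-\frac12\Delta-V+\frac12$ is nonnegative. Its kernel is spanned by $q$, and it has a spectral gap $\omega>0$. Let $P$ be the projection on $q$. Define
$$G=h^{-1}(1-P),\qquad R=(\tfrac12-\tfrac12\Delta)^{-1},\qquad K=QGQ,\qquad K'=Q(G-R)Q.$$
The resolvent identity gives
$$G-R=-RP+RV(1-P)R+RVGVR.\tag{2}$$
Since $RV^{1/2}$ is Hilbert–Schmidt, $K'$ is trace class and $K$ is Hilbert–Schmidt.

Put $\nu=\|\partial_1V\|$. The vectors $e_0=V/\sqrt\tau$, $e_1=\partial_1V/\nu$ and $e_2=\partial_2V/\nu$ are orthonormal. Let $\Pi$ project onto their orthogonal complement, and let $\Pi'$ project onto the span of $e_1,e_2$. We claim that
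$$\|\Pi K\Pi\|<1.\tag{3}$$

Suppose $Kf=kf$ with $k>0$ and $f\neq0$. Set $v=G(Qf)\perp Q$. Then $f=Qv/k$ and $hv=k^{-1}(1-P)Q^2v$. Since $L_+=2(h-Q^2)$,
$$0\le\langle v,L_+v\rangle=2(k^{-1}-1)\|Qv\|^2 .$$
Thus $0\le K\le1$. If $k=1$, then $L_+v$ is a multiple of $Q$. By (Q3) and the identity $L_+(Q+x\cdot\nabla Q)=-2Q$, the function $f$ lies in the span of $\partial_1V$, $\partial_2V$ and $2V+x\cdot\nabla V$. The last function is radial, and its inner product with $V$ is $\|V\|^2\ne0$. So this span meets the range of $\Pi$ only at $0$. Compactness gives (3).

We can now define the constants. Let $\gamma$ be Euler's constant, $a_0=(\int q)^2$ and $a_1=1$. Let $\det_2$ be the Hilbert–Schmidt regularized determinant. Set
$$\kappa=\theta(\log2-\gamma)+\tfrac12\operatorname{Tr}K'-\tfrac12\sum_{j=0}^2\langle e_j,Ke_j\rangle,$$
$$\mathcal D=e^\kappa\,{\det}_2(1-\Pi K\Pi)^{-1/2},\qquad A_b=(2\pi)^{b-3/2}\,\frac{\nu^2a_b\mathcal D}\tau .\tag{4}$$

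### 2.2 Removing the cutoff

**Lemma 5.** For $n\ge2$ and $\varepsilon\le1$, $\|\beta-\beta_1^\varepsilon\|_{L^n(\mathbb P)}\le Cn^{5/4}\varepsilon^{1/4}$.

*Proof.* For $f\ge0$ we have $\|p_r*f\|_\infty\le r^{-3/4}\|f\|_{4/3}$. For Brownian motion, the Markov property therefore bounds the $n$-th moment of $\int_0^1f(X_r)\,dr$ by $n!\,\Gamma(\frac14)^n\|f\|_{4/3}^n/\Gamma(1+\frac n4)$. Hence
$$\Big\|\int_0^1f(X_r)\,dr\Big\|_{L^n}\le Cn^{3/4}\|f\|_{4/3}.\tag{5}$$
This also holds for the bridge, because each half of it, run from its endpoint, has density at most $2$ with respect to Brownian motion.

We now use the Tanaka formula of Rosen and Yor. For $\varepsilon'<\varepsilon$ let $k=\int_{\varepsilon'}^\varepsilon p_r\,dr$. Then
$$\tfrac12\Delta k=p_\varepsilon-p_{\varepsilon'},\qquad k(0)=c_{\varepsilon'}-c_\varepsilon,\qquad\|k\|_{4/3}+\|\nabla k\|_{4/3}\le C\varepsilon^{1/4}.$$
Itô's formula gives
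$$\beta_1^{\varepsilon'}-\beta_1^\varepsilon=-\int_0^1k(X_1-X_r)\,dr+\int_0^1F_s\cdot dX_s,\qquad F_s=\int_0^s\nabla k(X_s-X_r)\,dr .$$
In both cases $(X_s-X_{s-r})_{r\le s}$ has the law of $(X_r)_{r\le s}$. By (5), the first term and each $F_s$ have $L^n$ norm at most $Cn^{3/4}\varepsilon^{1/4}$.

For the martingale part of $dX$, the Burkholder–Davis–Gundy inequality costs a factor $C\sqrt n$. The bridge drift $-X_s/(1-s)$ has $L^{2n}$ norm at most $C\sqrt{n/(1-s)}$, so Hölder's inequality gives the same bound for the drift part. Let $\varepsilon'\to0$. ∎

## 3. Proof of Theorem 1

### 3.1 Reduction to a local statement

Run $X$ on $[0,T]$ with $T\to\infty$, and let $\ell$ be its occupation measure. For $0<a\le1$ set
$$g^a=\frac\tau T\,p_{a/2}*\ell,\qquad Y^a=\frac\tau T\beta_T^a=\frac T{2\tau}\|g^a\|^2-\tau c_a .$$
Let $Y^0=\tau\beta_T/T$. By (1), it has the law of $\tau\beta+\theta\log T$. Lemma 5 with $n=T$ and Markov's inequality give
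$$\mathbb P\big(|Y^a-Y^0|>CTa^{1/4}\big)\le e^{-T}.\tag{6}$$

For the rest of this section, $\varepsilon=T^{-8}$, $g=g^\varepsilon$ and $Y=Y^\varepsilon$. We will prove that, for nonnegative $\varphi\in C_c(\mathbb R)$,
$$T^{-b-1/2}\,\mathbb E\big[e^Y\varphi(Y-T/2)\big]\longrightarrow A_b\int\varphi .\tag{7}$$

This implies Theorem 1. Indeed, by (6), $|Y-Y^0|\le C/T$ outside an event of probability $e^{-T}$. So, with $y=T/2-\theta\log T$,
$$\mathbb P\big(\tau\beta\in(y,y+1]\big)\sim A_b(1-e^{-1})T^{b+1/2}e^{-T/2}\sim A_b(1-e^{-1})(2y)^{b+1/2-\theta}e^{-y}.$$
Summing over $y,y+1,\dots$ gives the tail. The statements about $\mathbb Ee^{t\beta}=\int te^{tx}\mathbb P(\beta>x)\,dx$ follow because $b+\frac12-\theta>-1$.

Let $D$ be the disc of radius $T^2$ about $0$. Let $S$ be convolution with $p_{\varepsilon/2}$, and put $B=S1_D$. We will use the bound
$$\mathbb P(\operatorname{diam}X>T^2/4)\le Ce^{-cT^3}.\tag{8}$$

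### 3.2 Concentration near the translates of $V$

Write $d(g)=\inf_z\|g-V_z\|$.

**Lemma 6.** For all $\delta,y_0>0$ there is $c>0$ such that, for large $T$,
$$\mathbb P\big(|Y-T/2|\le y_0,\ d(g)>\delta\big)\le e^{-(1/2+c)T}.$$

*Proof.* Fix a small $\eta>0$. For $a\ge\varepsilon$, Plancherel's theorem gives $\|g-g^a\|^2\le\|g\|^2-\|g^a\|^2$. By (6), the right side is at most $Ca^{1/4}+o(1)$ outside an event of probability $2e^{-T}$. Fix $a$ so that this gives $\|g-g^a\|\le\eta/3$. By (8), we may also assume $X\subset D$.

The function $g^a$ is an average of translates of $\tau p_{a/2}$. By random sampling (Maurey's argument), it lies within $\eta/3$ of an average of $m=m(\eta)$ translates centred on the path. Round these centres to a fixed fine grid. We obtain $g_0$ with $\|g-g_0\|\le\eta$, belonging to a deterministic family of at most $T^{C(\eta)}$ functions. These functions and their second derivatives are bounded by $C(\eta)$.

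On the event in the lemma, $\|g\|^2=\tau+o(1)$. Hence
$$\|g_0\|\le\sqrt\tau+2\eta,\qquad d(g_0)\ge\delta-\eta,\qquad\langle g_0,\ell\rangle=\tfrac T\tau\langle g_0,g\rangle+o(1)\ge(1-C\eta)T.$$
For small $\eta$, the first two conditions and Lemma 4 give $\sup\operatorname{spec}(\frac12\Delta+g_0)\le\frac12-c_1$, where $c_1>0$ depends only on $\delta$. The kernel of $e^{T(\Delta/2+g_0)}$ is then at most $C(\eta)e^{(1/2-c_1)T}$.

By the Feynman–Kac formula and Markov's inequality, the third condition together with $X\subset D$ has probability at most $T^Ce^{-(1/2+c_1-C\eta)T}$. Take $\eta$ small and sum over $g_0$. ∎

### 3.3 Integrating over the base point

Let $\mathbb P_x$ be the law of $x+X$. Define a measure on paths and its generating function by
$$\mu=(2\pi T)^{-b}e^{\langle V,\ell\rangle-T/2}\,1_{\{X_T\in D\}}\int_D\mathbb P_x\,dx,\qquad Z(f)=\int e^{\langle f,\bar\ell\rangle}d\mu,$$
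where $\bar\ell=\ell-Tq^2dx$. By the Feynman–Kac formula,
$$e^{T\langle f,q^2\rangle}Z(f)=\begin{cases}\iint_{D\times D}e^{-T(h-f)}(x,y)\,dx\,dy,&b=0,\\[2pt]\int_De^{-T(h-f)}(x,x)\,dx,&b=1.\end{cases}\tag{9}$$

Let $\|f\|_*$ be the norm of multiplication by $f$ from $H^1$ to $H^{-1}$. Then $\|f\|_*\le C\|f\|$ and $|\langle f,Kf\rangle|\le C\|f\|_*^2$. Put
$$[f]=\|f\|_*+T^{-10}\|f\|_\infty .$$

**Lemma 7.** There is $\delta_0>0$ such that the following hold.

(a) Uniformly over complex bounded continuous $f$ with $[f]\le\delta_0$,
$$Z(f)=\big(a_b+O(\|f\|_*^{1/2})+o(1)\big)\exp\Big(\frac T{2\tau}\langle f,Kf\rangle+O(T\|f\|_*^3)\Big).$$

(b) Given $0<s_0<s_1$, there is $c>0$ such that $|Z(w+isV)|\le e^{-cT}$ whenever $w$ is real, $[w]\le c$, $s_0\le|s|\le s_1$ and $T$ is large.

*Proof.* (a) Outside the disc $|z|<\omega/4$ and the sector $|\arg(z-\omega/2)|<\pi/4$, the resolvent $(h-z)^{-1}:H^{-1}\to H^1$ is uniformly bounded. By a Neumann series, the same holds for $h-f$ when $\delta_0$ is small. Contour integration gives, in operator norm,
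$$e^{-t(h-f)}=e^{t\lambda}\,\psi\otimes\psi+O(e^{-\omega t/2}),\qquad t\ge1.$$
Here $|\lambda|<\omega/4$, $\int\psi^2=1$ and $\|\psi-q\|\le C\|f\|_*$. The Rayleigh–Schrödinger expansion is
$$\lambda=\langle f,q^2\rangle+\langle fq,Gfq\rangle+O(\|f\|_*^3),\qquad\langle fq,Gfq\rangle=\langle f,Kf\rangle/2\tau .$$

At $t=T^{-10}$, the Feynman–Kac formula bounds the $L^1\to L^2$ and $L^2\to L^\infty$ norms of $e^{-t(h-f)}$ by $CT^5$. Therefore, pointwise,
$$e^{-T(h-f)}(x,y)=e^{T\lambda}\big(\psi(x)\psi(y)+O(T^{10}e^{-\omega T/4})\big).$$

It remains to control $\psi$ in $L^1$. Test the eigenvalue equation against $\chi^2\bar\psi$, where $\chi=e^{\min(|x|,k)/2}$, and take real parts:
$$\tfrac38\|\chi\psi\|_{H^1}^2\le\int V\chi^2|\psi|^2+(\|f\|_*+|\lambda|)\|\chi\psi\|_{H^1}^2 .$$
Since $V\chi^2\le C$, letting $k\to\infty$ gives $\|e^{|x|/2}\psi\|\le C$. By Cauchy–Schwarz,
$$\|\psi-q\|_1\le C\|e^{|x|/4}(\psi-q)\|\le C\|f\|_*^{1/2}.$$
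Insert these estimates in (9).

(b) We first show that $\|e^{-(h-isV)}\|<1$ for $s\ne0$. Otherwise there are unit vectors $u_n$ such that $u_n(t)=e^{-t(h-isV)}u_n$ satisfies $\|u_n(1)\|\to1$. The energy identity gives
$$1-\|u_n(1)\|^2\ge2\omega\int_0^1\|(1-P)u_n(t)\|^2dt .$$
Along a subsequence, $u_n(t_1)$ thus converges to a nonzero multiple of $q$ for some $t_1<1/2$. The same inequality then forces $e^{-t(h-isV)}q$ to be a multiple of $q$ for all $t\le1/2$. Differentiating at $0$ makes $Vq$ a multiple of $q$, which is false.

For $f=w+isV$ with $\|w\|_*$ small, the energy identity also gives $\int_0^1\|e^{-t(h-f)}u\|_{H^1}^2dt\le C\|u\|^2$. By Duhamel's formula, $f\mapsto e^{-(h-f)}$ is Lipschitz for $\|\cdot\|_*$ on this set. By compactness in $s$, we get $\|e^{-(h-f)}\|\le e^{-c'}$ for $s_0\le|s|\le s_1$ and small $\|w\|_*$. Pass to kernels as in (a), and use (9). ∎

We need two further estimates. The first is
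$$\operatorname{Tr}(B^*KB)=2\tau c_\varepsilon+2\theta(\log2-\gamma)+\operatorname{Tr}K'+o(1).\tag{10}$$
Since $B,B^*\to1$ strongly, $\operatorname{Tr}(B^*K'B)\to\operatorname{Tr}K'$. In $\operatorname{Tr}(B^*QRQB)$, dropping $1_D$ costs $o(1)$ by the decay of $Q$. Writing $R(x)$ for the convolution kernel of $R$, what remains is
$$\int(Q*Q)(x)R(x)p_\varepsilon(x)\,dx=2\tau\int_0^\infty\frac{e^{-r/2}\,dr}{2\pi(r+\varepsilon)}+o(1)=2\tau c_\varepsilon+2\theta(\log2-\gamma)+o(1).$$
This proves (10).

The second estimate concerns an auxiliary white noise $\xi$. For every $\eta>0$,
$$[Bu]\le C\|u\|\quad(u\in L^2),\qquad\mathbb E\big([B\xi]\big)=O(T^\eta).\tag{11}$$
The first bound follows from $\|p_{\varepsilon/2}\|\le T^4$. For the second, write
$$f=B\xi=p_1*f+\operatorname{div}F,\qquad F=-\tfrac12\int_0^1\nabla p_r*f\,dr.$$
Then $\|f\|_*\le\|p_1*f\|_\infty+2\|F\|_\infty$. Since $\|\nabla p_r\|=C/r$, the Gaussian fields $p_1*f$, $F$ and $T^{-10}f$ have standard deviation at most $C(\log T)e^{-\operatorname{dist}(x,D)}$ at $x$. Their gradients have standard deviation at most $T^Ce^{-\operatorname{dist}(x,D)}$. Apply $\|F\|_\infty\le C_m\|F\|_m^{1-2/m}\|\nabla F\|_m^{2/m}$ to each field, with $m$ large. This proves (11).

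### 3.4 The Gaussian integral

Fix a small $\delta>0$. Define
$$\mathcal A=\{X\subset\tfrac12D,\ \|g-V\|\le\delta\},\qquad\zeta=\sqrt{\tau/T}\,B^*\bar\ell,$$
$$U=\tfrac12\|\Pi\zeta\|^2-\tau c_\varepsilon,\qquad W=\tfrac12\|\Pi'\zeta\|^2,\qquad M=\langle V,\bar\ell\rangle .$$
We have $SV-V=O(\varepsilon)$ in $L^2$ and in $L^\infty$. Hence, when $X\subset\frac12D$,
$$\big\|\zeta-\sqrt{T/\tau}\,(g-V)\big\|\le CT^{-7},\qquad M=\tfrac T\tau\langle V,g-V\rangle+O(T^{-7}).\tag{12}$$

We claim that
$$\mu(\mathcal A^c)\le e^{-c(\delta)\sqrt T}.\tag{13}$$
A path not contained in $\frac12D$ either has diameter greater than $T^2/4$ or avoids $\frac14D$. By (8) and the decay of $V$, these paths have $\mu$-mass at most $T^Ce^{-T/2}$.

The other paths in $\mathcal A^c$ have $\|\zeta\|\ge c\delta\sqrt T$. For each of them, (11) shows that the event
$$\{\langle\xi,\zeta\rangle\ge c\delta\sqrt T,\ [B\xi]\le T^{1/10}\}$$
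has probability at least $1/10$. By Fubini's theorem and Lemma 7(a), their mass is at most
$$10\,e^{-c\delta\sqrt T}\,\mathbb E\Big(Z\big(\sqrt{\tau/T}\,B\xi\big);\,[B\xi]\le T^{1/10}\Big)\le e^{-c\delta\sqrt T+CT^{1/5}} .$$
This proves (13).

Put $\mathsf O=\sqrt p\,\Pi+\sqrt{p'}\,\Pi'$. By (3), we can fix $\alpha\in(0,1)$ such that $\|\mathsf OK\mathsf O\|\le1-\alpha$ whenever $|p-1|\le\alpha$ and $0\le p'\le\alpha$.

**Proposition 8.** For all sufficiently small $\delta$, the following holds. Let $p,p'$ be as above. Let $\varphi\ge0$ be continuous and integrable, with compactly supported Fourier transform. Then
$$I(y)=\sqrt T\int_{\mathcal A}e^{pU+p'W}\varphi(M-y)\,d\mu$$
is bounded uniformly in $y$ and large $T$. Moreover $I(0)\to\Xi(p,p')\int\varphi$, where $\Xi$ does not depend on $\varphi$, and $\Xi(1,0)=a_b\mathcal D/\sqrt{2\pi}$.

*Proof.* Set
$$w=\sqrt{\tau/T}\,B\mathsf O\xi,\qquad n(\xi)=[B\mathsf O\xi],\qquad K_T=\mathsf OB^*KB\mathsf O .$$
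Then $\langle w,\bar\ell\rangle=\langle\xi,\mathsf O\zeta\rangle$, so
$$e^{pU+p'W}=e^{-p\tau c_\varepsilon}\,\mathbb E_\xi\,e^{\langle w,\bar\ell\rangle}.\tag{14}$$

The operator $\mathsf O-\sqrt p$ has finite rank. By (11) and Gaussian concentration,
$$\mathbb P(n>T^{1/20}+r)\le e^{-cr^2},\qquad r\ge0.\tag{15}$$
Also $K_T\to\mathsf OK\mathsf O$ in Hilbert–Schmidt norm. By (10), $\operatorname{Tr}K_T-2p\tau c_\varepsilon$ converges, and its limit is $2\kappa$ when $(p,p')=(1,0)$. Put
$$\Gamma_T=\exp\big(\tfrac12\langle\xi,K_T\xi\rangle-p\tau c_\varepsilon\big).$$
The formula $\mathbb Ee^{\langle\xi,A\xi\rangle/2}=e^{\operatorname{Tr}A/2}\det_2(1-A)^{-1/2}$ shows that $\Gamma_T$ is bounded in $L^{1+\alpha}$ and that $\mathbb E\Gamma_T$ converges. The limit is $\mathcal D$ when $(p,p')=(1,0)$.

*Step 1: very large noise.* On $\mathcal A$ we have $\|\zeta\|\le C\delta\sqrt T$. Weighting by $e^{\langle\xi,\mathsf O\zeta\rangle}$ shifts $\xi$ by $\mathsf O\zeta$, which changes $n$ by at most $C\delta\sqrt T$. By (15), restricting (14) to $\{n\le C_1\delta\sqrt T\}$ therefore changes it by a factor $1+o(1)$, uniformly on $\mathcal A$. Here $C_1$ is a large constant independent of $\delta$.

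*Step 2: intermediate noise.* Suppose $n\le C_1\delta\sqrt T$ with $\delta$ small. Lemma 7(a) gives
$$e^{-p\tau c_\varepsilon}Z(w)\le C\Gamma_T\,e^{Cn^3/\sqrt T}\le C\Gamma_T\,e^{C\delta(n-T^{1/20})_+^2}.$$
For small $\delta$, (15) and Hölder's inequality bound the right side in $L^{1+\alpha/2}$. Since $\varphi$ is bounded, the range $T^{1/10}<n\le C_1\delta\sqrt T$ contributes at most $Ce^{-cT^{1/5}}$ to $I(y)$. The choice of $\delta$ does not depend on $\varphi$.

*Step 3: removing $\mathcal A$.* If $n\le T^{1/10}$, then (13) and Lemma 7(a) give
$$\int_{\mathcal A^c}e^{\langle w,\bar\ell\rangle}d\mu\le\mu(\mathcal A^c)^{1/2}Z(2w)^{1/2}\le e^{-c\sqrt T}.$$
By Steps 1–3 and Fourier inversion, uniformly in $y$,
$$I(y)=(1+o(1))\frac{\sqrt T}{2\pi}\int\hat\varphi(s)e^{-isy}\,\mathbb E\Big(e^{-p\tau c_\varepsilon}Z(w+isV);\,n\le T^{1/10}\Big)ds+o(1).$$

*Step 4: evaluation.* On $\{n\le T^{1/10}\}$ we have $T\|w\|_*^3\le CT^{-1/5}$. Also $\langle e_0,Ke_0\rangle>0$, because $VQ$ is not a multiple of $Q$. So for $|s|\le s_0$, with $s_0$ small, Lemma 7(a) gives
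$$e^{-p\tau c_\varepsilon}|Z(w+isV)|\le C\Gamma_Te^{-cTs^2}.$$
The rest of the support of $\hat\varphi$ is negligible by Lemma 7(b). This proves the uniform bound.

For $s=\sigma/\sqrt T$ with $\sigma$ fixed, Lemma 7(a) gives, uniformly on $\{n\le T^{1/10}\}$,
$$e^{-p\tau c_\varepsilon}Z(w+isV)=(a_b+o(1))\,\Gamma_T\exp\Big(i\sigma\langle\xi,u_T\rangle-\tfrac12\sigma^2\langle e_0,Ke_0\rangle\Big),$$
where $u_T=\mathsf OB^*Ke_0$. In the expectation of the right side, uniform integrability lets us drop the restriction on $n$. The expectation then tends to $a_b(\lim\mathbb E\Gamma_T)e^{-v\sigma^2/2}$, where
$$v=\langle e_0,Ke_0\rangle+\big\langle\mathsf OKe_0,(1-\mathsf OK\mathsf O)^{-1}\mathsf OKe_0\big\rangle .$$
Dominated convergence in $\sigma$ gives the limit, with $\Xi=a_b(2\pi v)^{-1/2}\lim\mathbb E\Gamma_T$.

Finally, $v=1$ when $(p,p')=(1,0)$. Reversing the computation in the proof of (3) shows that $K$ fixes $2V+x\cdot\nabla V$. A multiple of this radial function has the form $e_0+u$ with $u=\Pi u$. Projecting the equation $K(e_0+u)=e_0+u$ gives
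$$u=(1-\Pi K\Pi)^{-1}\Pi Ke_0,\qquad\langle e_0,Ke_0\rangle+\langle e_0,Ku\rangle=1 .$$
Together these say that $v=1$. ∎

Let $m_T$ be the image of $\sqrt T\,e^U1_{\mathcal A}\,\mu$ under $(U,W,M)$. Fix a strictly positive function $\varphi_0$ admissible in Proposition 8, for example $(\sin x/x)^2+(\sin\pi x/\pi x)^2$. The uniform bound at $(p,p')=(1\pm\alpha,\alpha)$ gives
$$m_T\big(|U|+W\ge k,\ M\in[y,y+1]\big)\le Ce^{-\alpha k}\qquad\text{for all }k\ge0,\ y\in\mathbb R.\tag{16}$$

By linearity, the limit in Proposition 8 also holds for $\varphi_0(x)e^{iax}$ with any real $a$. The measures $\varphi_0(M)m_T$ are thus tight: use exponential moments for $U,W$ and Lévy's theorem for $M$. Their joint Laplace–Fourier transforms converge to a product. Hence
$$m_T\to m\otimes dM\quad\text{vaguely},\tag{17}$$
where $m$ is a measure in $(U,W)$ of total mass $\Xi(1,0)$.

### 3.5 Proof of (7)

Put $\Phi(z)=\big(\langle g,(e_j)_z\rangle\big)_{j=1,2}$, and define
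$$J(g)=\int_{\mathbb R^2}1_{\{\|g-V_z\|\le\delta\}}\,e^{-T|\Phi(z)|^2/2\tau}\,dz,\qquad J_T=\frac{2\pi\tau}{T\nu^2}.$$
We claim that, uniformly in $g$,
$$J(g)\le(1+C\delta)J_T,\qquad\text{and}\qquad J(g)\ge(1-C\delta-o(1))J_T\ \text{ if }d(g)\le\delta^2.\tag{18}$$

Since $\|V_z-V\|\asymp\min(|z|,1)$, the domain of integration lies in a disc of radius $C\delta$ about any one of its points. On that disc the derivative of $\Phi$ is $\nu\,\mathrm{Id}+O(\delta)$. So $\Phi$ is injective there, and a change of variables gives the upper bound. If $\|g-V_{z_0}\|\le2\delta^2$, then $|\Phi(z_0)|\le2\delta^2$, and the domain contains a disc of radius $c\delta$ about $z_0$. Its image contains a disc of radius $c'\delta$ about $0$. This gives the lower bound.

Now insert $J(g)$ in the expectation in (7), and translate the path by $-z$. The $z$-integral becomes an integral over the base point. A path with $\|g-V\|\le\delta$ must visit a fixed disc about $0$, so it belongs to $\mathcal A$ unless its diameter exceeds $T^2/4$. Paths of such diameter contribute $o(1)$, by (8) and (18).

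On $\mathcal A$, expanding $\|g\|^2$ about $V$ and using (12) gives, with uniform errors,
$$Y-\frac T2=M+U+W+\frac{M^2}{2T}+o(1),\qquad\frac T{2\tau}|\Phi(0)|^2=W+o(1).$$
Also $\langle V,\ell\rangle-T/2=M+T/2$. Therefore
$$\mathbb E\big[e^Y\varphi(Y-\tfrac T2)J(g)\big]=(2\pi T)^b\int_{\mathcal A}e^{U+\frac{M^2}{2T}+o(1)}\,\varphi\Big(M+U+W+\frac{M^2}{2T}+o(1)\Big)d\mu+o(1).$$

On $\mathcal A$ we have $M^2/2T\le C\delta|M|$. Wherever the integrand is nonzero, it follows that $|M|\le2(|U|+W)+C$. By (16), the region $|U|+W\ge k_0$ contributes at most
$$CT^{-1/2}\sum_{k\ge k_0}(k+1)e^{-(\alpha-C\delta)k}$$
to the integral. The series converges for small $\delta$. On the remaining bounded region we use (17). Letting $k_0\to\infty$, we obtain
$$\sqrt T\,(2\pi T)^{-b}\,\mathbb E\big[e^Y\varphi(Y-\tfrac T2)J(g)\big]\to\iint\varphi(M+U+W)\,dM\,dm=\frac{a_b\mathcal D}{\sqrt{2\pi}}\int\varphi .$$

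By Lemma 6, the event $d(g)>\delta^2$ contributes $o(1)$ to the expectation in (7). By (18), every limit point of the left side of (7) thus lies within a factor $1\pm C\delta$ of $A_b\int\varphi$. Let $\delta\to0$. This proves (7) and Theorem 1. ∎

## 4. Proof of Theorem 2

Take $b=1$. Let $\Sigma$ be independent of $\beta$, with the spectrally negative $1$-stable law
$$\mathbb Ee^{t\Sigma}=e^{t\log t/2\pi}\quad(t>0),\qquad|\mathbb Ee^{ik\Sigma}|=e^{-|k|/4}.$$
By (H2), (1) and dominated convergence, for $0<t<t_0$,
$$\lim_{L\to\infty}L^{-2}\,\mathbb E\operatorname{Tr}e^{-tH_{\Lambda_L}}=\frac{\mathbb Ee^{t(\beta+\Sigma)}}{2\pi t}=\frac1{2\pi}\int e^{-t\lambda}\,\mathbb P(\beta+\Sigma>-\lambda)\,d\lambda .$$
The continuity theorem for Laplace transforms shows that $N$ has density
$$\rho(\lambda)=\frac1{2\pi}\,\mathbb P(\beta+\Sigma>-\lambda).\tag{19}$$
The characteristic function of $\beta+\Sigma$ decays exponentially, so $\rho$ is real analytic. Since $\Sigma$ has full support, $\rho$ increases strictly from $0$ to $1/2\pi$.

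Theorem 1 gives $\mathbb P(\beta>x)\le C(1+x_+)^{3/2-\theta}e^{-\tau x}$ for all real $x$. Also $\Sigma_+$ has all exponential moments. Conditioning on $\Sigma$ and using dominated convergence,
$$\frac{\mathbb P(\beta+\Sigma>E)}{\mathbb P(\beta>E)}\to\mathbb Ee^{\tau\Sigma}=\tau^\theta .$$
Thus $\rho(-E)\sim\tau C_*E^{3/2-\theta}e^{-\tau E}$. Integration gives the asymptotics of $N$. ∎

## 5. Proof of Theorem 3

### 5.1 The first moment in a square

For large $r$ and all $\lambda$,
$$(r-\sqrt r)^2N(\lambda-C/r)\le\mathbb EN_{\Lambda_r}(\lambda)\le r^2N(\lambda).\tag{20}$$
The eigenvalue comparisons used to prove this hold for $\varepsilon>0$ and pass to the limit by (H1).

The upper bound follows from Dirichlet bracketing, by tiling a large square with copies of $\Lambda_r$.

For the lower bound, take squares $\Lambda^j$ of side $r$ centred on $(r-\sqrt r)\mathbb Z^2$. Choose $\chi_j$ supported in $\Lambda^j$ with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le C/r$. The map $u\mapsto(\chi_ju)_j$ is an isometry. By the IMS localization formula, it increases the quadratic form by at most $C\|u\|^2/r$. The min–max principle gives
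$$N_{\Lambda_L}(\lambda-C/r)\le\sum_{j:\,\Lambda^j\cap\Lambda_L\ne\emptyset}N_{\Lambda^j}(\lambda).$$
Take expectations, divide by $L^2$, and let $L\to\infty$.

### 5.2 One deep eigenvalue per square

Fix $\delta>0$. Call a square $\Lambda$ *bad* at level $E$ in either of two cases:

* $N_\Lambda(-E)\ge2$;
* $N_\Lambda(-E)=1$, and the normalized ground state is at distance greater than $\delta$ from the set $\{\pm q_{E,z}:z\in\mathbb R^2\}$.

**Lemma 9.** There is $c=c(\delta)>0$ such that, for large $E$ and every square of side at most $E$,
$$\mathbb E\big[N_\Lambda(-E);\,\Lambda\text{ bad}\big]\le e^{-(\tau+c)E}.$$

*Proof.* Dilate space by $\sqrt{2E}$, and put $\sigma=(2E)^{-1/2}$ and $\varepsilon'=2E\varepsilon\le1$. Then $H_{\Lambda,\varepsilon}/2E$ becomes
$$-\tfrac12\Delta-\sigma\xi_{\varepsilon'}+\sigma^2c_\varepsilon$$
on a square of side at most $E^2$, with a new white noise $\xi$. The level $-E$ becomes $-1/2$. Let $\mathcal E_\xi$ be the quadratic form of this operator.

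We use the exponential transform of Hairer and Labbé [HaL]. Set
$$\Psi=\int_0^1p_s*\xi_{\varepsilon'}\,ds,\qquad\Theta=\tfrac12\big(|\nabla\Psi|^2-\mathbb E|\nabla\Psi|^2\big).$$
Then $\frac12\Delta\Psi=p_1*\xi_{\varepsilon'}-\xi_{\varepsilon'}$, and
$$\tfrac12\mathbb E|\nabla\Psi|^2=\frac1{2\pi}\iint_{[0,1]^2}\frac{ds\,ds'}{(s+s'+\varepsilon')^2}=c_\varepsilon+O(\log E).$$
For $u=e^{\sigma\Psi}v$, integration by parts gives
$$\mathcal E_\xi(u)=\tfrac12\int e^{2\sigma\Psi}|\nabla v|^2-\int\big(\sigma p_1*\xi_{\varepsilon'}+\sigma^2\Theta+O(\sigma^2\log E)\big)u^2 .$$

The spectral density of $\Psi$ is $O((1+|k|)^{-4})$. By Wick's formula, that of $\Theta$ is $O((1+|k|)^{-2}\log(2+|k|))$. Consider the norms $\|\Psi\|_{C^{3/4}}$, $\|p_1*\xi_{\varepsilon'}\|_\infty$ and $\|\Theta\|_{H^{-1/2}}$, smoothly localized to a unit square. By hypercontractivity and Kolmogorov's criterion, each of their moments is bounded uniformly in $\varepsilon'$. By a union bound, there is an event $\mathcal K$ of probability at least $1/2$ on which these norms are at most $E^{1/4}$ on every relevant unit square.

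Products of two $H^1$ functions lie in $H^{1/2}$, and $C^{3/4}$ functions are multipliers of $H^{1/2}$. Summing over unit squares, we find on $\mathcal K$ that $e^{\sigma\Psi}=1+o(1)$ uniformly on the dilated square, and
$$\mathcal E_\xi(u)\ge\tfrac12\|\nabla v\|^2-o(1)\|v\|_{H^1}^2 .$$
Here $o(1)$ refers to $E\to\infty$ and is uniform in $\varepsilon'$.

Let $\varrho>0$. By the Gaussian isoperimetric inequality, outside an event of probability $e^{-\varrho^2/2\sigma^2}=e^{-\varrho^2E}$, we can write $\xi=\xi^0+f/\sigma$ with $\xi^0\in\mathcal K$ and $\|f\|\le\varrho$. Using the transform associated with $\xi^0$, we obtain
$$\mathcal E_\xi(u)\ge\tfrac12\|\nabla v\|^2-\langle\tilde g,v^2\rangle-o(1)\|v\|_{H^1}^2,\qquad\|\tilde g\|\le(1+o(1))\varrho,\tag{21}$$
where $\tilde g$ is $e^{2\sigma\Psi}(p_{\varepsilon'/2}*f)$ restricted to the square. The errors do not depend on $\varrho$.

By (21), the number of eigenvalues below $-1/2$ is at most the number of eigenvalues of $-\frac14\Delta-\tilde g$ below $-1/4$. The Lieb–Thirring inequality bounds the sum of the moduli of the negative eigenvalues of this operator by $C\|\tilde g\|^2$. Hence
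$$\mathbb P\big(N_\Lambda(-E)>C\varrho^2\big)\le e^{-\varrho^2E}.\tag{22}$$

Next take $\varrho^2=\tau+c_1$ with $c_1$ small. Let $u$ be an eigenfunction with eigenvalue below $-1/2$, normalized so that $\|v\|=1$. By (21) and (Q1), $\|\nabla v\|$ is bounded, so
$$\langle\tilde g,v^2\rangle-\tfrac12\|\nabla v\|^2\ge\tfrac12-o(1).$$
By Lemma 4, there is $z$ such that $\tilde g$ is close to $V_z$ and $u$ is close to $\pm q_z$. We can make both distances as small as we wish by decreasing $c_1$. The first condition determines $z$ up to a small error, so two such eigenfunctions cannot be orthogonal. Therefore
$$\mathbb P(\Lambda\text{ bad})\le e^{-(\tau+c_1)E}.\tag{23}$$

We have proved (22) and (23) uniformly for small $\varepsilon$. Both events are open under the convergence in (H1), so the bounds hold for $H_\Lambda$ by Fatou's lemma. Finally,
$$\mathbb E[N_\Lambda(-E);\,\Lambda\text{ bad}]\le k_0\,\mathbb P(\Lambda\text{ bad})+\sum_{k\ge k_0}\mathbb P\big(N_\Lambda(-E)>k\big).$$
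Taking $k_0$ to be a large constant completes the proof. ∎

### 5.3 Conclusion

Pack $\Lambda_L$ with a regular array of $(1+o(1))L^2/r^2$ squares of side $r=a_L/2$, separated by gaps of width $1$. Let $H'$ be the direct sum of the corresponding independent operators. Denote its eigenvalues by $\lambda_n'$ and its eigenfunctions by $\phi_n'$, each supported in one square.

Fix $x\in\mathbb R$ and put $E=a_L-x/\tau$. Theorem 2 and (20) give
$$L^2N(-E)\to e^x,\qquad\mathbb EN_{\Lambda_r}(-E)=(1+o(1))\,e^x\,\frac{r^2}{L^2}.$$
By Lemma 9, the expected number of eigenvalues below $-E$ in bad squares is at most $L^2e^{-(\tau+c)E}\to0$.

The Poisson limit theorem for independent rare events now applies. The points $\tau(\lambda_n'+a_L)$, marked by the centres of their squares divided by $L$, converge to the Poisson process in Theorem 3. Since $\delta$ is arbitrary and $E/a_L\to1$, the distance from $\phi_n'$ to $\{\pm q_{a_L,z}\}$ tends to $0$ in probability.

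It remains to compare $H'$ with $H_{\Lambda_L}$. Dirichlet bracketing gives $\lambda_n\le\lambda_n'$. So
$$N_{\Lambda_L}(-E)-\#\{n:\lambda_n'<-E\}$$
is a nonnegative integer. By (20), its mean is at most $L^2N(-E)-e^x+o(1)\to0$. The two counting functions therefore agree, with probability tending to $1$, at any fixed finite set of values of $x$. Taking finer and wider grids gives $\lambda_n'-\lambda_n\to0$ in probability for each $n$.

Let $P_n$ and $P_n'$ project onto the first $n$ eigenfunctions of $H_{\Lambda_L}$ and $H'$. For $\varepsilon>0$, the eigenfunctions of $H'$ are orthonormal trial functions for the large square. Expanding them in its eigenbasis gives
$$\sum_{j\le n}(\lambda_j'-\lambda_j)\ge\tfrac12(\lambda_{n+1}-\lambda_n)\,\|P_n-P_n'\|_{\mathrm{HS}}^2 .$$
This passes to $\varepsilon=0$ whenever $\lambda_n<\lambda_{n+1}$ and $\lambda_n'<\lambda_{n+1}'$. By the Poisson limit, these gaps are bounded away from $0$ in probability. Thus $P_n-P_n'\to0$ for every $n$, and so $\min_\pm\|\phi_n\pm\phi_n'\|\to0$ in probability. This proves the statement about the profile.

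Finally, if $z$ lies outside the square supporting $\phi_n'$, then at least half the mass of $q_{a_L,z}^2$ lies outside that square. So $z_n$ belongs to that square with probability tending to $1$. Since $r/L\to0$, the joint convergence follows. ∎
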